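\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbb P}\def\E{\mathbb E}
\def\G{\mathbb G}\def\HH{\mathbb H}\def\D{\mathbb D}\def\F{\mathbb F}
\def\cZ{\mathcal Z}\def\cE{\mathcal E}\def\cT{\mathcal T}
\def\cM{\mathcal M}\def\cF{\mathcal F}\def\cI{\mathcal I}
\def\eps{\varepsilon}\def\tw{\mathrm{tw}}\def\1{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{The area law and the quantum Ising critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

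\begin{document}
\maketitle

\begin{abstract}
We prove that the ground state of the transverse-field Ising model on $\Z^d$ obeys an area law for entanglement, uniformly up to and including its critical point. For $d\ge3$ this holds for every region and every R\'enyi index $\alpha\ge1/2$, in particular for the von Neumann entropy. For $d=2$ it holds for rectangles and every $\alpha>1$, and up to one logarithm for every region and every $\alpha\ge1/2$. To our knowledge, no such bound was known at the critical point in any dimension $d\ge2$.

We start from the two-replica percolation that Alcalde L\'opez, Heeney and Lis used to couple the Ising magnetisation field with the Gaussian free field. R\'enyi entropies turn out to be the costs of topological events for this percolation. Its FKG property then bounds the entanglement across a plane of symmetry by a two-point function. An inequality of Ding, Song and Sun allows us to treat cuts without symmetry.
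\end{abstract}

\tableofcontents

\section{Introduction}

This article relates the \emph{entanglement entropy} of the quantum Ising model to its \emph{two-point function}. The first is a nonlinear functional of the whole ground state and is hard to bound. The second has been under control since the discovery of the infrared bound.

The \emph{area law} asserts that the entanglement between a region and its complement is of the order of their common boundary, see the review \cite{ECP}. Nearly all proofs of area laws use a spectral gap, and without one the law can fail. The entropy of the critical Ising chain diverges logarithmically \cite{CC}, and a Fermi surface produces a logarithmic violation in every dimension \cite{Wolf}. Field theory and simulations nevertheless predict that the law survives at the Ising quantum critical point in two or more dimensions \cite{MFS,HR}. This prediction is our subject.

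We approach it through a construction from planar random geometry. Alcalde L\'opez, Heeney and Lis \cite{AHL} study one Ising model by taking two copies and building a percolation $\omega=\omega^+\cup\omega^-$, split according to the product of the two spins. In their work it gives a geometric meaning to the twist field of the free boson. R\'enyi entropies are expectations of twist operators too, since they compare a space-time with a branched cover of it. We show that such a twist conditions $\omega^-$ to contain no cycle winding an odd number of times around the branch locus. This event is monotone, so correlation inequalities apply to it.

\subsection{Main results}

Let $V$ be a finite set with couplings $J_{uv}\ge0$. The transverse-field Ising Hamiltonian on $(\mathbb C^2)^{\otimes V}$ is
\[
H=-\sum_{\{u,v\}}J_{uv}Z_uZ_v-\sum_{u}X_u,
\]
where $X_u,Z_u$ are Pauli matrices. By the Perron--Frobenius theorem it has a unique ground state $\psi$, with energy $E_0$. We view $\psi$ as a positive function on $\{\pm1\}^V$, using the basis in which the $Z_u$ are diagonal.

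For $A\subset V$, let $\rho_A$ be the reduced density matrix of $\psi$ and set
\[
S_\alpha(A)=\frac1{1-\alpha}\log\tr\rho_A^\alpha .
\]
As limits, $S_1$ is the von Neumann entropy and $S_\infty=-\log\|\rho_A\|$. The function $\alpha\mapsto S_\alpha$ is non-increasing, and $\tr\rho_A^\alpha\ge\|\rho_A\|^\alpha$ gives
\begin{equation}\label{eq:renyi}
S_\alpha\le\frac{\alpha}{\alpha-1}\,S_\infty\qquad(\alpha>1).
\end{equation}
We write $\partial A$ for the set of pairs $uv$ with $u\in A$, $v\in V\setminus A$ and $J_{uv}>0$.

\medskip\noindent\textbf{Statement of the area laws.}
Take $V=\Lambda$ a finite subset of $\Z^d$, with $J_{uv}=\lambda$ for nearest neighbours and $J_{uv}=0$ otherwise. Let $\lambda_c=\lambda_c(d)\in(0,\infty)$ be the threshold for spontaneous magnetisation at zero temperature \cite{BG}. Constants $c,C\in(0,\infty)$ depend only on $d$.

\begin{theorem}[Area law in dimensions $d\ge3$]\label{thm:high}
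Let $d\ge3$ and $0<\lambda\le\lambda_c$. For all finite $A\subset\Lambda\subset\Z^d$ and all $\alpha\in[1/2,\infty]$,
\[
c\lambda^2|\partial A|\le S_\alpha(A)\le C|\partial A| .
\]
\end{theorem}

\begin{theorem}[Area law in the plane]\label{thm:plane}
Let $d=2$ and $0<\lambda\le\lambda_c$.
\begin{enumerate}
\item[(i)] For all finite non-empty $A\subset\Lambda\subset\Z^2$ and all $\alpha\in[1/2,\infty]$,
\[
c\lambda^2|\partial A|\le S_\alpha(A)\le C|\partial A|\log(2|A|).
\]
\item[(ii)] Let $Q$ be an $a\times b$ rectangle and $\Lambda_N=\{-N,\dots,N\}^2$. For all $\alpha\in(1,\infty]$,
\[
\limsup_{N\to\infty}\frac1{|\Lambda_N|}\sum_{x:\,Q+x\subset\Lambda_N}S^{\Lambda_N}_\alpha(Q+x)\le C\frac{\alpha}{\alpha-1}(a+b).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
It is a standard consequence of Griffiths' inequalities that the reduced density matrices converge as $\Lambda\uparrow\Z^d$, with a translation-invariant limit. Both theorems therefore pass to the infinite-volume ground state. There, part (ii) and the lower bound say that $S_\alpha(Q)$ is of order $a+b$ for every $\alpha>1$. This includes $S_2$, the entropy measured in quantum Monte Carlo simulations.
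\end{remark}

\noindent\textbf{Statement of the inequalities on general graphs.}
The bounds on $S_{1/2}$ come from inequalities valid for arbitrary couplings. Define
\[
G_{uv}(t)=\langle Z_u\psi,\,e^{-t(H-E_0)}Z_v\psi\rangle,\qquad G_u=G_{uu}.
\]
The spectral theorem shows that $G_u$ is non-increasing and that $2G_{uv}\le G_u+G_v$.

We call $A$ a \emph{mirror cut} if there is an involution $\theta$ of $V$ that preserves $J$, maps $A$ onto $V\setminus A$, and is such that every pair in $\partial A$ has the form $\{u,\theta u\}$. The basic example is one half of a box of even side length.

\begin{theorem}[Mirror cuts]\label{thm:mirror}
For every mirror cut,
\[
S_{1/2}(A)\le\sum_{u\in A}J_{u,\theta u}\int_0^\infty G_u(t)\,dt .
\]
\end{theorem}

The constant $1$ is optimal: for two spins with $J\to0$, both sides are $J/2+o(J)$. Without symmetry we lose a factor of two.

\begin{theorem}[General cuts]\label{thm:general}
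For every $A\subset V$ and $T>0$,
\[
S_{1/2}(A)\le\sum_{uv\in\partial A}J_{uv}\int_0^T\big(G_u(t)+G_v(t)\big)dt+2\sum_{u\in A}G_u(T)^{1/2}.
\]
\end{theorem}

\begin{remark}
For $\lambda<\lambda_c$ the susceptibility is finite \cite{BG}. Theorem \ref{thm:general} then gives $S_{1/2}(A)\le C(d,\lambda)|\partial A|$ for all regions, also when $d=1$ or $d=2$.
\end{remark}

\subsection{Further discussion and context}

The closest earlier work is that of Grimmett, Osborne and Scudo \cite{GOS}. They used the space-time random-cluster model to bound the entanglement of the Ising chain at small $\lambda$. Their method rests on exponential mixing, which is lost at $\lambda_c$. General theorems for gapped systems, such as Hastings' in one dimension \cite{Has} or the stability of the area law along gapped paths \cite{VMV}, have constants that blow up as the gap closes.

Among gapless systems, area laws are known for free bosons \cite{PEDC} and for ground states given by an explicit tensor network \cite{VWPC}. The critical Ising model is neither. The theorems of Masanes \cite{Mas} and of Brand\~ao and Cramer \cite{BC} give area laws up to logarithms under hypotheses on the low-lying spectrum or the specific heat. As far as we know, these hypotheses have not been verified at the Ising critical point.

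The percolation $\omega$ has a history before \cite{AHL}. It appears in \cite{CMR,CMW}, and the joint FKG property of its two colours is due to Glazman and Lammers \cite{GL}. Writing R\'enyi entropies as partition functions of branched covers is the usual replica trick \cite{CC}. Caraglio and Gliozzi \cite{CG} expressed these in terms of the topology of ordinary random-cluster configurations, for numerical purposes. That a cover can only lower the partition function is a special case of a theorem of Ruozzi \cite{Ruo}. We need a bound in the opposite direction.

\subsection{Conjectures}

We fall short of a complete picture in two places. We do not treat the ordered phase $\lambda>\lambda_c$. Also, for $d=2$ and $\lambda=\lambda_c$, our bound on the von Neumann entropy carries a logarithm. By Theorem \ref{thm:general}, the following statement would remove it.

\begin{conj}
For $d=2$ and $\lambda=\lambda_c$, the integral $\int_0^\infty G_u(t)\,dt$ is bounded uniformly in $\Lambda$ and $u$.
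\end{conj}

One expects $G_u(t)\approx t^{-1-\eta}$ with $\eta>0$. Strict power decay has recently been announced for the classical three-dimensional model, see the references in \cite{Scal}. We do not know it for the quantum model and do not use it.

\subsection{About the proof}

Besides the classical inequalities of Griffiths, FKG and Messager--Miracle-Sol\'e, and Holevo's bound, we use two inputs.

\begin{theorem}[Infrared bound \cite{Bj}, after \cite{DLS}]\label{thm:IR}
Consider the model on a torus of even side length at inverse temperature $\beta$. Let
\[
c(x,t)=\frac{\tr(e^{-(\beta-t)H}Z_xe^{-tH}Z_0)}{\tr e^{-\beta H}},\qquad
\hat c(k,l)=\sum_x\int_0^\beta c(x,t)e^{ik\cdot x+ilt}dt .
\]
For all allowed momenta $k\in(-\pi,\pi]^d$ and frequencies $l\in\frac{2\pi}\beta\Z$ with $(k,l)\ne0$,
\[
0\le\hat c(k,l)\le\frac{C}{\lambda|k|^2+l^2}.
\]
\end{theorem}

\begin{theorem}[Ding, Song and Sun \cite{DSS}]\label{thm:DSS}
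In a finite ferromagnetic Ising model with an arbitrary external field, $\Cov(\sigma_x,\sigma_y)$ is at most the zero-field correlation $\langle\sigma_x\sigma_y\rangle$.
\end{theorem}

Letting fields tend to infinity and using FKG for the lower bound, we get for every set of vertices $P$ and every $s\in\{\pm1\}^P$ that
\begin{equation}\label{eq:DSS}
0\le\Cov(\sigma_x,\sigma_y\mid\sigma_P=s)\le\langle\sigma_x\sigma_y\rangle .
\end{equation}

The argument has three parts.
\begin{itemize}
\item For a mirror cut, space-time is a double cover of a cone, and $e^{-S_{1/2}}$ is the probability that $\omega^-$ has no odd cycle on that cone. Forbidding such cycles helps $\omega^+$. This yields an inequality of method-of-images type, from which Theorem \ref{thm:mirror} follows. Together with the infrared bound, it already proves the critical area law across a hyperplane for $d\ge3$. The same percolation gives all the lower bounds.
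\item A general cut has no cone. We keep the reflection in time and pin the spins on a space-time wall one by one. Here \eqref{eq:DSS} takes over the role of the FKG property of $\omega$.
\item In the plane every scale could contribute equally, which is the source of the logarithm. For $\alpha>1$ we prove a sum rule showing that all scales share one budget. Random pinning with a variance decrement goes back to \cite{Mon,RT}. Combining Theorem \ref{thm:DSS} with an interpolation of this kind is an idea of Bauerschmidt and Dagallier \cite{BD}, who used it for log-Sobolev inequalities.
\end{itemize}

\noindent\textbf{Outline.} Section \ref{sec:coupling} expresses entropies as probabilities for $\omega$. Section \ref{sec:prop} bounds these probabilities from both sides and proves Theorem \ref{thm:mirror}. Section \ref{sec:pin} contains the pinning estimates. Theorems \ref{thm:high} and \ref{thm:plane} are proved in Section \ref{sec:proofs}, using the two-point bounds of Appendix \ref{app}.

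\section{The discrete coupling}\label{sec:coupling}

\subsection{Definition and main properties}

Let $\G$ be a finite graph with couplings $K_{xy}\ge0$. Let $\cZ=\sum_\sigma\exp(\sum_{xy}K_{xy}\sigma_x\sigma_y)$ be the partition function of the zero-field Ising model on $\G$, and $\langle\cdot\rangle$ its expectation.

\begin{definition}[{\cite[Section 2.1]{AHL}}]
Under $\P$, let $\sigma,\tilde\sigma$ be independent Ising models on $\G$ and put $\tau=\sigma\tilde\sigma$. Let $\eta$ be an independent bond percolation with parameters $p_{xy}=1-e^{-4K_{xy}}$. Then $\omega$ consists of the edges of $\eta$ along which both $\sigma$ and $\tilde\sigma$ are constant, and $\omega^\pm$ is the part of $\omega$ on which $\tau=\pm1$.
\end{definition}

For a set of vertices $S$, consider the subgraph induced by $S$ with the doubled couplings $2K$. Let $z(S)$ be its Ising partition function and $\phi_S$ its free FK-Ising measure, whose edge parameters are the $p_{xy}$. Put $U=\{\tau=+1\}$. Since
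\begin{equation}\label{eq:untw}
\sigma_x\sigma_y+\tilde\sigma_x\tilde\sigma_y=\sigma_x\sigma_y(1+\tau_x\tau_y),
\end{equation}
the law of $U$ is $\nu(U)=z(U)z(U^c)/\cZ^2$. Given $U$, the restrictions $\sigma_U$ and $\sigma_{U^c}$ are independent Ising models with couplings $2K$. By the Edwards--Sokal coupling, $\omega^+$ and $\omega^-$ are then independent with laws $\phi_U$ and $\phi_{U^c}$.

Now fix a set $\cE$ of edges. The model \emph{twisted along $\cE$} gives the pair $(\sigma,\tilde\sigma)$ the weight
\[
\exp\Big(\sum_{xy\notin\cE}K_{xy}(\sigma_x\sigma_y+\tilde\sigma_x\tilde\sigma_y)+\sum_{xy\in\cE}K_{xy}(\sigma_x\tilde\sigma_y+\tilde\sigma_x\sigma_y)\Big).
\]
It is a ferromagnetic Ising model on a double cover of $\G$. Denote its partition function by $\cZ^\tw$ and its expectation by $\langle\cdot\rangle^\tw$. A cycle is \emph{odd} if it contains an odd number of edges of $\cE$. Set
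\[
\cT=\{\omega^-\text{ contains no odd cycle}\},\qquad r(U)=\P(\cT\mid U)=\phi_{U^c}(\text{no odd cycle}).
\]

\begin{prop}[Twisting is conditioning]\label{prop:twist}
We have $\cZ^\tw/\cZ^2=\P(\cT)$. In the twisted model, $U$ has law $\nu(U)r(U)/\P(\cT)$. Given $U$, the restriction $\sigma_U$ is an Ising model with couplings $2K$, independent of $\sigma_{U^c}$.
\end{prop}

\begin{proof}
On an edge of $\cE$ we have $\sigma_x\tilde\sigma_y+\tilde\sigma_x\sigma_y=\sigma_x\sigma_y(\tau_x+\tau_y)$. Compare this with \eqref{eq:untw}. Given $U$, the only effect of the twist is to reverse the sign of the coupling on the edges of $\cE$ inside $U^c$. Let $z^\tw(U^c)$ be the resulting partition function on $U^c$.

Expand each edge weight using
\[
e^{2K_{xy}s}=e^{2K_{xy}}\big(1-p_{xy}+p_{xy}\1[s=1]\big),\qquad s=\pm1 .
\]
An open edge then forces opposite spins if it belongs to $\cE$, and equal spins otherwise. These constraints have no solution if there is an open odd cycle. If there is none, they have two solutions per cluster, as in the untwisted model. Hence $z^\tw(U^c)=z(U^c)r(U)$, and all the claims follow.
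\end{proof}

\subsection{The space-time graph}

We return to the quantum model. Fix $\eps\in(0,1/2)$ and an integer $n\ge3/\eps$. The graph $\HH$ has vertex set $V\times\{0,\dots,n\}$ and two kinds of edges.
\begin{itemize}
\item \emph{Horizontal} edges join $(u,k)$ to $(v,k)$ for $k\ge1$, with coupling $\eps J_{uv}$.
\item \emph{Vertical} edges join $(u,k)$ to $(u,k+1)$. Their coupling is given by $e^{-2K}=\tanh\eps$ for $k\ge1$, and by $e^{-2K}=\tanh(\eps/2)$ for $k=0$.
\end{itemize}
For $s\in\{\pm1\}^V$, let $\psi_{\eps,n}(s)$ be the partition function of $\HH$ with the spins at level $0$ fixed to $s$.

Let $\D$ be the graph on $V\times\{-n,\dots,n\}$ obtained by reflecting $\HH$ in level $0$, and write $x^*$ for the reflection of $x$. Then $\cZ_\D=\|\psi_{\eps,n}\|^2$, and the spins at level $0$ have law $\psi_{\eps,n}^2/\|\psi_{\eps,n}\|^2$. We assign the time $0$ to level $0$, and the time $\pm(k-\frac12)\eps$ to level $\pm k$. In what follows, $\lim$ means $n\to\infty$ followed by $\eps\to0$.

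\begin{lemma}[Trotter limit]\label{lem:trotter}
We have $\lim\psi_{\eps,n}/\|\psi_{\eps,n}\|=\psi$. For $T\in(0,\infty]$,
\begin{equation}\label{eq:riemann}
\lim\ \eps\sum_{1\le k\le n\wedge(T/2\eps)}\langle\sigma_{(u,k)}\sigma_{(v,-k)}\rangle_\D=\frac12\int_0^TG_{uv}(t)\,dt .
\end{equation}
The summand tends to $G_{uv}(t)$ when $2k\eps\to t$.
\end{lemma}

\begin{proof}
Put $D=\exp(\eps\sum J_{uv}Z_uZ_v)$ and $E=\exp(\eps\sum X_u)$. Up to a constant factor, $\psi_{\eps,n}=(E^{1/2}DE^{1/2})^n\1$. Both $E^{1/2}DE^{1/2}$ and $D^{1/2}ED^{1/2}$ are positive definite matrices with positive entries, of the form $e^{-\eps H_\eps}$ with $H_\eps\to H$. The first of these gives the convergence to $\psi$.

As $n\to\infty$, the summand in \eqref{eq:riemann} tends to $G^\eps_{uv}((2k-1)\eps)$, where $G^\eps$ is defined like $G$ from the second matrix. We have $G^\eps\to G$ locally uniformly. By spin-flip symmetry, $Z_u$ maps the ground state of $H_\eps$ into its orthogonal complement. Since $V$ is fixed, the gap of $H_\eps$ stays bounded below, so $G^\eps$ decays exponentially, uniformly for small $\eps$. The Riemann sums therefore converge.
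\end{proof}

For a mirror cut we also define the \emph{cone} $\F$. It is the subgraph of $\D$ induced by $A\times\{-n,\dots,n\}$, together with the \emph{seam}: the edges $\{(u,k),(u,-k)\}$ for $k\ge1$, with coupling $\eps J_{u,\theta u}$.

\begin{prop}[Entropies as probabilities]\label{prop:formulas}\
\begin{enumerate}
\item[(i)] For any $A$, twist $\D$ along the edges $\{(u,0),(u,1)\}$ with $u\in A$. Then $e^{-S_2(A)}=\lim\P_\D(\cT)$.
\item[(ii)] For a mirror cut, twist $\F$ along its seam. The twisted model is the Ising model on $\D$, and $e^{-S_{1/2}(A)}=\lim\P_\F(\cT)$.
\end{enumerate}
\end{prop}

\begin{proof}
Regard $\psi_{\eps,n}$ as a matrix $\Psi$ with rows indexed by the spins in $A$ and columns by the spins in $V\setminus A$. Write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. By Lemma \ref{lem:trotter}, $\rho_A=\lim\Psi\Psi^{\mathsf T}/\|\Psi\|_2^2$. In particular,
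\begin{equation}\label{eq:nuclear}
S_{1/2}(A)=\lim\,2\log\big(\|\Psi\|_1/\|\Psi\|_2\big).
\end{equation}

(i) Summing over the spins off level $0$ gives
\[
\cZ_\D^\tw=\sum_{a,\tilde a,b,\tilde b}\Psi(a,b)\Psi(\tilde a,\tilde b)\Psi(\tilde a,b)\Psi(a,\tilde b)=\tr\big[(\Psi\Psi^{\mathsf T})^2\big].
\]
Now divide by $\cZ_\D^2=\|\Psi\|_2^4$ and use Proposition \ref{prop:twist}.

(ii) Use $\theta$ to identify rows with columns. Let $F(\xi,a)$ be the Boltzmann weight of the half $A\times\{0,\dots,n\}$, with spins $a$ at level $0$ and $\xi$ at the other levels. Then $\Psi=F^{\mathsf T}BF$, where
\[
B(\xi,\xi')=\prod_{u\in A,\,k\ge1}\exp\big(\eps J_{u,\theta u}\,\xi_{(u,k)}\xi'_{(u,k)}\big).
\]
The matrix $B$ is a tensor product of positive semidefinite matrices. Hence $\Psi$ is positive semidefinite and $\|\Psi\|_1=\tr\Psi$. This trace is the partition function of $\HH$ with each $(u,0)$ glued to $(\theta u,0)$. After renaming $(\theta u,k)$ as $(u,-k)$ for $u\in A$, the glued graph is $\F$. So $\|\Psi\|_1=\cZ_\F$.

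Given a configuration on $\D$, and for $u\in A$, call $\sigma_{(u,k)}$ its spin at $(u,k)$ and $\tilde\sigma_{(u,k)}$ its spin at $(\theta u,-k)$. The two edges of $\D$ that join the columns of $u$ and $\theta u$ at levels $\pm k$ contribute
\[
\eps J_{u,\theta u}\big(\sigma_{(u,k)}\tilde\sigma_{(u,-k)}+\tilde\sigma_{(u,k)}\sigma_{(u,-k)}\big).
\]
This is a twisted seam edge. All other edges come in untwisted pairs. Thus $\cZ_\F^\tw=\cZ_\D=\|\Psi\|_2^2$, and we conclude by \eqref{eq:nuclear} and Proposition \ref{prop:twist}.
\end{proof}

\section{Properties of the representation}\label{sec:prop}

\subsection{Correlation inequalities}

The next lemma is an instance of the FKG property of $(\tau,\omega^+,-\omega^-)$, see \cite[Proposition 3.1]{AHL} and \cite{GL}. The case we need has a short proof, which we include.

\begin{lemma}[Images inequality]\label{lem:images}
For any $\G$, any $\cE$ and any vertices $x,y$,
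\[
\langle\sigma_x\sigma_y\rangle\le\langle\sigma_x\sigma_y\rangle^\tw+\langle\sigma_x\tilde\sigma_y\rangle^\tw .
\]
\end{lemma}

\begin{proof}
By Griffiths' inequalities, the logarithm of the uniform average of $\exp(\sum_{vw\in F}2K_{vw}\sigma_v\sigma_w)$ over all spins is an increasing and supermodular function of the edge set $F$. Induced edge sets satisfy
\[
E(S\cup S')\supset E(S)\cup E(S'),\qquad E(S\cap S')=E(S)\cap E(S').
\]
It follows that $z(S\cup S')z(S\cap S')\ge z(S)z(S')$. Hence $\nu$ satisfies the FKG lattice condition.

Let $g(U)=\1[x,y\in U]\,\phi_U(x\leftrightarrow y)$ be the conditional probability that $\omega^+$ connects $x$ to $y$. Free FK measures increase with the graph, so both $g$ and $r$ are increasing functions of $U$.

Given $U$, the variable $\sigma_x\sigma_y+\sigma_x\tilde\sigma_y=\sigma_x\sigma_y(1+\tau_y)$ has mean $2g(U)$. By Proposition \ref{prop:twist}, this is true in the twisted model as well as under $\P$. Under $\P$ the term $\sigma_x\tilde\sigma_y$ has mean zero. Therefore
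\[
\langle\sigma_x\sigma_y\rangle=2\nu[g]\le2\,\frac{\nu[gr]}{\nu[r]}=\langle\sigma_x\sigma_y+\sigma_x\tilde\sigma_y\rangle^\tw .\qedhere
\]
\end{proof}

\begin{prop}[The cost of a twist]\label{prop:cost}
For any $\G$ and $\cE$,
\[
-\log\P(\cT)\le2\sum_{xy\in\cE}K_{xy}\langle\sigma_x\sigma_y\rangle^\tw .
\]
\end{prop}

For $xy\in\cE$, the spins $\sigma_x$ and $\sigma_y$ are not neighbours in the cover. They are far apart when the edge is far from the branch locus, and this is what makes the bound useful.

\begin{proof}
Multiply the couplings on $\cE$ by $s\in[0,1]$. At $s=0$ we have $\cZ^\tw=\cZ^2$. By the symmetry $\sigma\leftrightarrow\tilde\sigma$ and Lemma \ref{lem:images},
\[
\frac{d}{ds}\log\frac{\cZ^2}{\cZ^\tw}=2\sum_{xy\in\cE}K_{xy}\big(\langle\sigma_x\sigma_y\rangle_s-\langle\sigma_x\tilde\sigma_y\rangle_s^\tw\big)\le2\sum_{xy\in\cE}K_{xy}\langle\sigma_x\sigma_y\rangle_s^\tw .
\]
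The twisted model is a ferromagnet, so the right-hand side is largest at $s=1$. Integrate over $s$ and use Proposition \ref{prop:twist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
Apply Proposition \ref{prop:cost} to the cone and its seam. By Proposition \ref{prop:formulas}(ii),
\[
S_{1/2}(A)\le\lim\ 2\sum_{u\in A}\sum_{k=1}^n\eps J_{u,\theta u}\langle\sigma_{(u,k)}\sigma_{(u,-k)}\rangle_\D .
\]
The claim follows from \eqref{eq:riemann}.
\end{proof}

\subsection{Finite energy and short odd cycles}

In this subsection $V=\Lambda\subset\Z^d$ and $\lambda\le\lambda_c$. Let $I_t$ be the set of levels of $\D$ whose time lies in $[-t,t]$.

\begin{lemma}\label{lem:finite}
There is $c_0=c_0(d)>0$ with the following property. Let $P\subset\Lambda$ with $|P|\le2$, and let $s\in\{\pm1\}$. Conditionally on all spins of $\D$ outside $P\times I_2$, the probability that $\sigma=s$ on $P\times I_1$ is at least $c_0$.
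\end{lemma}

\begin{proof}
The horizontal edges touching $P\times I_2$ have total coupling at most $20d\lambda_c$. Deleting them changes conditional probabilities by a factor of at most $e^{40d\lambda_c}$. After the deletion the columns are independent. Each one is a spin flipping at rate one, observed at the times of the levels, and conditioned on its values at one time below $-2$ and one time above $2$. Such a bridge equals $s$ throughout $[-1,1]$ with probability at least $\frac14(1-e^{-2})^2e^{-2}$.
\end{proof}

\begin{prop}\label{prop:lower}
For all $A\subset\Lambda$ and all $\alpha>0$, we have $S_\alpha(A)\ge c\lambda^2|\partial A|$.
\end{prop}

\begin{proof}
Twist $\D$ as in Proposition \ref{prop:formulas}(i). For $uv\in\partial A$, let $B_{uv}$ be the event that the following hold in the ladder $\{u,v\}\times I_1$:
\begin{itemize}
\item $\sigma=+1$ and $\tilde\sigma=-1$ at every vertex;
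\item all vertical edges belong to $\eta$;
\item $\eta$ contains a rung at a positive level and a rung at a negative level.
\end{itemize}
The two rungs close a cycle of $\omega^-$ with exactly one twisted edge. So $B_{uv}$ is incompatible with $\cT$.

There are $O(1/\eps)$ vertical edges in the ladder, each missing from $\eta$ with probability at most $\eps^2$. There are at least $1/(2\eps)$ rungs on either side of level $0$. By Lemma \ref{lem:finite}, for small $\eps$ the event $B_{uv}$ has probability at least
\[
q=\tfrac12c_0^2(1-e^{-2\lambda})^2,
\]
even conditionally on the spins in all other columns and on $\eta$ outside the ladder.

We can choose at least $|\partial A|/(4d)$ vertex-disjoint pairs in $\partial A$. Hence $\P_\D(\cT)\le(1-q)^{|\partial A|/(4d)}$, which gives $S_2(A)\ge q|\partial A|/(4d)$. Finally, $S_\alpha\ge S_\infty\ge S_2/2$ by \eqref{eq:renyi}.
\end{proof}

\section{Cuts without symmetry}\label{sec:pin}

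\subsection{Pinning a wall}

Without a mirror, $\|\Psi\|_1$ is no longer a partition function. We bound it by writing $\Psi$ as a sum of matrices of rank one. As in Theorem \ref{thm:mirror}, each edge across the cut will cost a correlation with its reflection in time.

\begin{proof}[Proof of Theorem \ref{thm:general}]
\textbf{Step 1. The wall.} Let $\ell=\lfloor T/2\eps\rfloor$ and $n>\ell$. Consider a horizontal edge $xy$ of $\HH$ at a level $k\le\ell$, lying over a pair in $\partial A$. Let $K$ be its coupling. Replace it by a path $x,w,y$ with couplings $K'$, where $\cosh2K'=e^{2K}$. Summing over $\sigma_w$ restores the original edge, up to a constant factor. Do this for all such edges, and for their reflections in $\D$.

Given all other spins, $\sigma_w$ has mean $\frac12\tanh(2K')(\sigma_x+\sigma_y)$, and $\tanh^2(2K')=1-e^{-4K}$. This has two consequences. First, under any conditioning on other spins,
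\begin{equation}\label{eq:var}
\Var(\sigma_w)\ge e^{-4K}.
\end{equation}
Second,
\begin{equation}\label{eq:mid}
\langle\sigma_w\sigma_{w^*}\rangle_\D\le K\big\langle(\sigma_x+\sigma_y)(\sigma_{x^*}+\sigma_{y^*})\big\rangle_\D .
\end{equation}

Let $W$ consist of the midpoints $w$ in $\HH$, together with the \emph{lid} $A\times\{\ell+1\}$. This set separates $A\times\{0\}$ from the rest of level $0$ in $\HH$. So the contribution $\Psi_s$ of the configurations with $\sigma_W=s$ to the matrix $\Psi$ has rank one. Let $\mathbf P$ be the Ising measure on $\D$. By reflection,
\[
\|\Psi_s\|_1^2=\|\Psi_s\|_2^2=\|\Psi\|_2^2\;\mathbf P(\sigma_W=\sigma_{W^*}=s).
\]
The triangle inequality gives
\begin{equation}\label{eq:roots}
\frac{\|\Psi\|_1}{\|\Psi\|_2}\le\sum_{s\in\{\pm1\}^W}\mathbf P(\sigma_W=\sigma_{W^*}=s)^{1/2}.
\end{equation}

\noindent\textbf{Step 2. One vertex at a time.} Let $W'\subset W$ and $w\in W\setminus W'$, and condition on $\sigma_{W'}=\sigma_{(W')^*}=s'$. The conditioned measure is reflection invariant, so $\sigma_w$ and $\sigma_{w^*}$ equal $+1$ with the same probability $p$. Let $4\gamma$ be their covariance. By \eqref{eq:DSS}, $0\le4\gamma\le\langle\sigma_w\sigma_{w^*}\rangle_\D$.

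Both spins equal $+1$ with probability $p^2+\gamma$, and both equal $-1$ with probability $(1-p)^2+\gamma$. Moreover,
\[
\sqrt{p^2+\gamma}+\sqrt{(1-p)^2+\gamma}\le1+\min\Big\{\frac{\gamma}{2p(1-p)},\ 2\sqrt\gamma\Big\}.
\]
For a midpoint we use the first bound, together with \eqref{eq:var} in the form $4p(1-p)\ge e^{-4K}$. For a vertex of the lid we use the second. Thus adding $w$ to $W'$ multiplies the corresponding sum of square roots by at most $1+a_w$, where
\[
a_w=\begin{cases}\frac12e^{4K}\langle\sigma_w\sigma_{w^*}\rangle_\D&\text{for a midpoint,}\\[2pt] \langle\sigma_w\sigma_{w^*}\rangle_\D^{1/2}&\text{for a vertex of the lid.}\end{cases}
\]
By induction, the right-hand side of \eqref{eq:roots} is at most $\exp(\sum_wa_w)$.

\smallskip\noindent\textbf{Step 3. The limit.} By \eqref{eq:nuclear}, it remains to bound $2\sum_wa_w$ in the limit. By Lemma \ref{lem:trotter}, the lid contributes $2\sum_{u\in A}G_u(T)^{1/2}$. The midpoints over $uv\in\partial A$ have $K=\eps J_{uv}$. By \eqref{eq:mid} and \eqref{eq:riemann}, they contribute at most
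\[
\frac{J_{uv}}2\int_0^T(G_u+2G_{uv}+G_v)\,dt\le J_{uv}\int_0^T(G_u+G_v)\,dt .\qedhere
\]
\end{proof}

\subsection{The main estimate in the plane}

Let $I(\cdot\,;\cdot)$ denote Shannon mutual information, and let the spins have law $\mu=\psi^2$. Then
\begin{equation}\label{eq:sandwich}
S_\infty(A)\le I(\sigma_A;\sigma_{V\setminus A})\le S_1(A).
\end{equation}
The second inequality is Holevo's bound \cite{Hol}. For the first, let $\mu',\mu''$ be the marginals on $A$ and $V\setminus A$. Testing the matrix $\psi$ against the unit vectors $\sqrt{\mu'}$ and $\sqrt{\mu''}$, and applying Jensen's inequality, gives
\[
\|\rho_A\|^{1/2}\ge\sum_{a,b}\mu(a,b)\sqrt{\frac{\mu'(a)\mu''(b)}{\mu(a,b)}}\ge\exp\big(-\tfrac12I(\sigma_A;\sigma_{V\setminus A})\big).
\]

The following estimate bounds the information across all vertical cuts of a rectangle at once.

\begin{prop}[Sum rule]\label{prop:sum}
Let $R\subset\Z^2$ be a rectangle, and let $R_j$ be the union of its first $j$ columns. Consider a strictly positive probability measure on $\{\pm1\}^R$. Suppose that for all $P\subset R$, all $s$ and all $x,y\notin P$,
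\begin{equation}\label{eq:hyp}
\Var(\sigma_x\mid\sigma_P=s)\ge\kappa,\qquad 0\le\Cov(\sigma_x,\sigma_y\mid\sigma_P=s)\le\frac M{|x-y|}\quad(x\ne y).
\end{equation}
Then
\[
\sum_jI(\sigma_{R_j};\sigma_{R\setminus R_j})\le6M\kappa^{-2}|R| .
\]
\end{prop}

\begin{proof}
Order $R$ column by column, so that each $R_j$ is an initial segment. Let $\cM\subset R$ contain each site with probability $p\in(0,1)$, independently of everything else. Put $\cM_y=\{x\in\cM:x<y\}$, and let $\cF_y$ be the $\sigma$-algebra generated by $\cM_y$ and the spins on it. Define
\[
L_y=\sum_{x<y}\sigma_x,\qquad F_y=\Cov(L_y,\sigma_y\mid\cF_y),\qquad f=\frac1{|R|}\sum_{y\in R}\E F_y .
\]

\noindent\textbf{Step 1. A bound on $f$.} We follow $v_y=\E\Var(L_y\mid\cF_y)$ as $y$ moves to its successor. If $y\notin\cM$, the conditional variance increases by
\[
2F_y+\Var(\sigma_y\mid\cF_y)\le2F_y+1 .
\]
If $y\in\cM$, the binary variable $\sigma_y$ is revealed. The conditional variance then decreases on average by $F_y^2/\Var(\sigma_y\mid\cF_y)\ge F_y^2$.

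The sequence $v_y$ starts at $0$ and is still non-negative after the last site. Therefore
\[
0\le\sum_y\E\big[(1-p)(2F_y+1)-pF_y^2\big].
\]
By Jensen's inequality, $pf^2\le(1-p)(2f+1)$. Solving this quadratic inequality gives
\begin{equation}\label{eq:f}
\frac p{1-p}\,f\le1+\frac1{\sqrt{1-p}} .
\end{equation}

\noindent\textbf{Step 2. Differentiating in $p$.} Let
\[
\Phi(p)=\sum_j\E\,I(\sigma_{\cM\cap R_j};\sigma_{\cM\setminus R_j}),
\]
where the information is computed for fixed $\cM$. This is a polynomial with $\Phi(0)=0$, and we must bound $\Phi(1)$. By Russo's formula, $\Phi'(p)$ is the sum over $j$ and $x$ of the expected gain from including $x$ in $\cM$. We treat the terms with $x\in R_j$. The other terms obey the same bound, by reversing the order.

For $x\in R_j$, the chain rule shows that the gain is
\[
I\big(\sigma_x;\sigma_{\cM\setminus R_j}\mid\sigma_{(\cM\cap R_j)\setminus\{x\}}\big)=\sum_{y\in\cM\setminus R_j}I\big(\sigma_x;\sigma_y\mid\sigma_{\cM_y\setminus\{x\}}\big).
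\]
Since $I(\sigma_x;\sigma_y\mid\sigma_{\cM_y})$ vanishes when $x\in\cM$, the expected gain equals
\[
\frac p{1-p}\sum_{y\notin R_j}\E\,I(\sigma_x;\sigma_y\mid\sigma_{\cM_y}).
\]
Relative entropy is at most the $\chi^2$-divergence, so the mutual information of two binary variables is at most their squared correlation coefficient. By \eqref{eq:hyp},
\[
\E\,I(\sigma_x;\sigma_y\mid\sigma_{\cM_y})\le\kappa^{-2}\,\E\big[\Cov(\sigma_x,\sigma_y\mid\cF_y)^2\big]\le\frac{M\kappa^{-2}}{|x-y|}\,\E\Cov(\sigma_x,\sigma_y\mid\cF_y).
\]
A pair $x<y$ is separated by at most $|x-y|$ of the cuts, which cancels the denominator. The terms with $x\in R_j$ thus add up to at most $\frac p{1-p}M\kappa^{-2}f|R|$. By \eqref{eq:f},
\[
\Phi'(p)\le2M\kappa^{-2}|R|\Big(1+\frac1{\sqrt{1-p}}\Big).
\]
The last factor has integral $3$ over $(0,1)$.
\end{proof}

\section{Proofs of the area laws}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:high} and \ref{thm:plane}(i)]
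The lower bounds are Proposition \ref{prop:lower}. For the upper bounds it suffices to take $\alpha=1/2$. We may assume $\partial A\neq\emptyset$, as otherwise $\psi$ is a product across the cut.

Combine Theorem \ref{thm:general} with Lemma \ref{lem:IR}(i), noting that $G_u(T)\le T^{-1}\int_0^TG_u$. For $d\ge3$, let $T\to\infty$. For $d=2$, take $T=(2|A|)^3$. The second term in Theorem \ref{thm:general} is then at most $C$, and the first is at most $C|\partial A|\log(2|A|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}(ii)]
\textbf{Step 1. The hypotheses of the sum rule.} For every finite $\Lambda$, the measure $\mu=\psi^2$ is the limit of the law of level $0$ in $\D$. It satisfies \eqref{eq:hyp} on $\Lambda$ with absolute constants $\kappa$ and $M$. Indeed, the variance bound comes from Lemma \ref{lem:finite}, and the covariance bound from \eqref{eq:DSS} and Lemma \ref{lem:IR}(ii).

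So for each rectangle $R\subset\Lambda$, Proposition \ref{prop:sum} applies both to the marginal on $R$ and to the conditional law given any value of $\sigma_{\Lambda\setminus R}$. Put $C_0=6M\kappa^{-2}$.

\smallskip\noindent\textbf{Step 2. Averaging.} For $S\subset\Lambda_N$, write $I_N(S)=I(\sigma_S;\sigma_{\Lambda_N\setminus S})$. If $h$ denotes Shannon entropy, then $I_N(S)=h(S)+h(\Lambda_N\setminus S)-h(\Lambda_N)$. Hence $I_N$ is submodular. For a disjoint union $R=S\cup S'$, the same formula gives
\begin{equation}\label{eq:split}
I_N(S)+I_N(S')-I_N(R)=I(\sigma_S;\sigma_{S'})+I(\sigma_S;\sigma_{S'}\mid\sigma_{\Lambda_N\setminus R}).
\end{equation}

Any sequence $N\to\infty$ has a subsequence along which
\[
\cI(S)=\lim_N\frac1{|\Lambda_N|}\sum_{x:\,S+x\subset\Lambda_N}I_N(S+x)
\]
exists for all finite $S\subset\Z^2$. Each summand is at most $|S|\log2$, so translates near the boundary do not matter. The function $\cI$ is therefore submodular and translation invariant.

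Write $\cI(a,b)$ for its value on an $a\times b$ rectangle, with $\cI(0,b)=\cI(a,0)=0$. Submodularity, applied to a rectangle and its shift by one unit, shows that $\cI(a,b)$ is concave in each variable. By \eqref{eq:renyi} and \eqref{eq:sandwich}, it is enough to prove that $\cI(a,b)\le4C_0(a+b)$.

\smallskip\noindent\textbf{Step 3. Doubling.} For $0\le j\le2a$, let
\[
\Delta(j)=\cI(j,b)+\cI(2a-j,b)-\cI(2a,b).
\]
This function is concave and vanishes at both ends, so $\sum_j\Delta(j)\ge a\Delta(a)$. On the other hand, \eqref{eq:split} and Step 1 give $\sum_j\Delta(j)\le2C_0\cdot2ab$. Hence
\[
2\cI(a,b)\le\cI(2a,b)+4C_0b .
\]
In terms of the density $i(a,b)=\cI(a,b)/(ab)$, this reads $i(a,b)\le i(2a,b)+2C_0/a$. In the same way, $i(a,b)\le i(a,2b)+2C_0/b$. Iterating,
\[
i(a,b)\le i(2^ka,2^kb)+4C_0\Big(\frac1a+\frac1b\Big).
\]
By \eqref{eq:sandwich} and part (i) of the theorem, $i(2^ka,2^kb)\to0$ as $k\to\infty$. This completes the proof.
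\end{proof}

\appendix
\section{Estimates for Ising correlations}\label{app}

We record the standard consequences of the infrared bound that were used above.

\begin{lemma}\label{lem:IR}
Let $\lambda\le\lambda_c$, and let $\Lambda\subset\Z^d$ be finite.
\begin{enumerate}
\item[(i)] For all $T>0$, the integral $\int_0^TG_u(t)\,dt$ is at most $C$ if $d\ge3$, and at most $C\log(2+T)$ if $d=2$.
\item[(ii)] If $d=2$ and $u\ne v$, then $G_{uv}(0)\le C/|u-v|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Griffiths' inequalities, $G_{uv}(t)$ is non-negative and increases with $\lambda$ and with $\Lambda$. It is continuous in $\lambda$, so we may assume $\lambda_c/2\le\lambda<\lambda_c$.

In Theorem \ref{thm:IR}, let $\beta$ and the side length tend to infinity. The functions $c(x,t)$, extended periodically in $t$, are uniformly Lipschitz in $t$. So they converge along a subsequence, and we keep the name $c$ for the limit. Griffiths' inequalities give $G_{uv}(t)\le c(u-v,t)$.

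Since there is no spontaneous magnetisation, comparison with plus boundary conditions shows that $c$ vanishes at infinity. Its spectral measure therefore has no atom at the origin. By Theorem \ref{thm:IR}, this measure has a density at most $C/(|k|^2+l^2)$ on $(-\pi,\pi]^d\times\R$.

(i) By Parseval's identity,
\[
\int_\R e^{-|t|/T}c(0,t)\,dt\le C\int dk\int_\R\frac{T^{-1}\,dl}{(T^{-2}+l^2)(|k|^2+l^2)}=C\pi\int\frac{dk}{|k|(|k|+T^{-1})}.
\]
The last integral is bounded for $d\ge3$, and is at most $C\log(2+T)$ for $d=2$.

(ii) Integrating over $l$, we see that $c(\cdot,0)$ has spectral density at most $C/|k|$. Let $g(x)\le c(x,0)$ be the increasing limit of $G_{0x}(0)$ as $\Lambda\uparrow\Z^2$. The Messager--Miracle-Sol\'e inequalities \cite{MMS}, for the reflections in the axes and diagonals of $\Z^2$, give $g(x)\le g(y)$ whenever $\|x\|_\infty\ge\|y\|_1$.

Let $B=\{0,\dots,m-1\}^2$ with $m=\lfloor\|x\|_\infty/2\rfloor+1$. Then
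\[
g(x)\le\frac1{|B|^2}\sum_{y,y'\in B}c(y-y',0)\le C\int\frac{|\hat\1_B(k)|^2}{|B|^2}\,\frac{dk}{|k|}\le\frac Cm .
\]
In the last step we used $|\hat\1_B|\le|B|$ for $|k|\le1/m$, and Parseval's identity for $|k|>1/m$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHL} T.~Alcalde L\'opez, L.~Heeney and M.~Lis. The Ising magnetisation field and the Gaussian free field. arXiv:2602.05886, 2026.
\bibitem{BD} R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{Bj} J.~E.~Bj\"ornberg. Infrared bound and mean-field behaviour in the quantum Ising model. \emph{Comm. Math. Phys.} 323, 2013.
\bibitem{BG} J.~E.~Bj\"ornberg and G.~R.~Grimmett. The phase transition of the quantum Ising model is sharp. \emph{J. Stat. Phys.} 136, 2009.
\bibitem{BC} F.~G.~S.~L.~Brand\~ao and M.~Cramer. Entanglement area law from specific heat capacity. \emph{Phys. Rev. B} 92, 2015.
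\bibitem{CC} P.~Calabrese and J.~Cardy. Entanglement entropy and quantum field theory. \emph{J. Stat. Mech.}, P06002, 2004.
\bibitem{CG} M.~Caraglio and F.~Gliozzi. Entanglement entropy and twist fields. \emph{J. High Energy Phys.} 11, 2008.
\bibitem{CMR} L.~Chayes, J.~Machta and O.~Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93, 1998.
\bibitem{CMW} L.~Chayes, D.~McKellar and B.~Winn. Percolation and Gibbs states multiplicity for ferromagnetic Ashkin--Teller models on $\Z^2$. \emph{J. Phys. A} 31, 1998.
\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem{DLS} F.~J.~Dyson, E.~H.~Lieb and B.~Simon. Phase transitions in quantum spin systems with isotropic and nonisotropic interactions. \emph{J. Stat. Phys.} 18, 1978.
\bibitem{ECP} J.~Eisert, M.~Cramer and M.~B.~Plenio. Area laws for the entanglement entropy. \emph{Rev. Mod. Phys.} 82, 2010.
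\bibitem{GL} A.~Glazman and P.~Lammers. Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models. \emph{Comm. Math. Phys.} 406, 2025.
\bibitem{GOS} G.~R.~Grimmett, T.~J.~Osborne and P.~F.~Scudo. Entanglement in the quantum Ising model. \emph{J. Stat. Phys.} 131, 2008.
\bibitem{Has} M.~B.~Hastings. An area law for one-dimensional quantum systems. \emph{J. Stat. Mech.}, P08024, 2007.
\bibitem{Hol} A.~S.~Holevo. Bounds for the quantity of information transmitted by a quantum communication channel. \emph{Probl. Inf. Transm.} 9, 1973.
\bibitem{HR} S.~Humeniuk and T.~Roscilde. Quantum Monte Carlo calculation of entanglement R\'enyi entropies for generic quantum systems. \emph{Phys. Rev. B} 86, 2012.
\bibitem{Mas} Ll.~Masanes. Area law for the entropy of low-energy states. \emph{Phys. Rev. A} 80, 2009.
\bibitem{MMS} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17, 1977.
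\bibitem{MFS} M.~A.~Metlitski, C.~A.~Fuertes and S.~Sachdev. Entanglement entropy in the $O(N)$ model. \emph{Phys. Rev. B} 80, 2009.
\bibitem{Mon} A.~Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19, 2008.
\bibitem{PEDC} M.~B.~Plenio, J.~Eisert, J.~Drei{\ss}ig and M.~Cramer. Entropy, entanglement, and area: analytical results for harmonic lattice systems. \emph{Phys. Rev. Lett.} 94, 2005.
\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{Proc. SODA}, 2012.
\bibitem{Ruo} N.~Ruozzi. The Bethe partition function of log-supermodular graphical models. \emph{Adv. Neural Inf. Process. Syst.} 25, 2012.
\bibitem{Scal} Scaling relations for the three-dimensional Ising model. Preprint, arXiv:2612.27027, 2026.
\bibitem{VMV} K.~Van Acoleyen, M.~Mari\"en and F.~Verstraete. Entanglement rates and area laws. \emph{Phys. Rev. Lett.} 111, 2013.
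\bibitem{VWPC} F.~Verstraete, M.~M.~Wolf, D.~P\'erez-Garc\'ia and J.~I.~Cirac. Criticality, the area law, and the computational power of projected entangled pair states. \emph{Phys. Rev. Lett.} 96, 2006.
\bibitem{Wolf} M.~M.~Wolf. Violation of the entropic area law for fermions. \emph{Phys. Rev. Lett.} 96, 2006.
\end{thebibliography}

\end{document}
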